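# An Approximation Scheme for $\mathcal H$-Treewidth in Single-Exponential Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal H$ be a hereditary and union-closed graph class. Jansen, de Kroon, and Włodarczyk showed that an oracle for $\mathcal H$-deletion suffices to 5-approximate $\mathcal H$-treewidth in single-exponential time. We replace 5 by $1+\varepsilon$. Our algorithm runs in time $(2/\varepsilon)^{O(k)}n^{O(1/\varepsilon)}$ and calls the oracle with solution size at most $k+1$. The result is new even for ordinary treewidth, where the best ratio known in time $2^{O(k)}n^{O(1)}$ was 2. We also prove that $n^{\Omega(1/\varepsilon)}$ oracle calls are necessary, so the oracle alone does not yield an exact FPT algorithm. Finally, assuming $\mathrm P\ne\mathrm{NP}$, we refute the conjecture of the same authors on $\mathcal H$-deletion parameterized by $\mathcal H$-treewidth.

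## 1 Introduction

**Background and motivation.** Eiben, Ganian, Hamm, and Kwon [11] introduced $\mathcal H$-treewidth, written $\mathrm{tw}_{\mathcal H}$. It is a variant of treewidth in which parts of the graph that belong to $\mathcal H$ are free of charge, provided that each attaches to a single bag. It is bounded both by the treewidth and by the number of vertex deletions needed to reach $\mathcal H$. Algorithms that exploit it first need a decomposition of small width.

Jansen, de Kroon, and Włodarczyk gave FPT algorithms returning width polynomial in the optimum [13]. They later obtained width $5k+5$ for every hereditary and union-closed class [14]. That algorithm takes $O(8^kkn(n+m))$ time and calls an oracle for $\mathcal H$-deletion with parameter $2k+2$. Agrawal et al. [1] compute the exact value when $\mathcal H$ is also CMSO-definable and its deletion problem is FPT. Their algorithm is non-uniform and has no explicit dependence on $k$.

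More is known for ordinary treewidth. Bodlaender et al. [4] asked for the best ratio achievable in time $2^{O(k)}n^{O(1)}$, and Korhonen [16] reached 2. Korhonen and Lokshtanov [17] reached $1+\varepsilon$ in time $k^{O(k/\varepsilon)}n^4$, and the exact value in time $2^{O(k^2)}n^4$. In polynomial time, every constant ratio is NP-hard to achieve [5].

**Our contribution: an approximation scheme.** Every ratio above 1 can be achieved in single-exponential time, under the hypotheses of [14].

**Theorem 1.** *Let $\mathcal H$ be hereditary and union-closed. There is an algorithm with oracle access to $\mathcal H$-deletion that, given an $n$-vertex graph $G$, an integer $k$, and a rational $0<\varepsilon\le1$, outputs a tree $\mathcal H$-decomposition of width at most $(1+\varepsilon)k$ or correctly reports $\mathrm{tw}_{\mathcal H}(G)>k$. It runs in time $(2/\varepsilon)^{O(k)}n^{O(1/\varepsilon)}$. Every oracle call is on an induced subgraph of $G$ and has parameter at most $k+1$.*

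The price, compared to [14], is a larger base, a larger polynomial, and exponential space. When $\mathcal H$ contains only the null graph, the oracle is trivial and we obtain the following. To our knowledge, no ratio below 2 was known in single-exponential time.

**Corollary 2.** *For every fixed $\varepsilon>0$, treewidth can be $(1+\varepsilon)$-approximated in time $2^{O(k)}n^{O(1)}$.*

We use the local improvement method of [3, 16, 17], which reduces the task to breaking up one large bag $W$. We do this by dynamic programming over separators, in the tradition of [2]. There are too many separators of size $k+1$ to try them all, so we round them.

Suppose we know a small set $F$ such that each component of $G-F$ contains only $O(\varepsilon k)$ vertices of an unknown separator $S$. After guessing how $S$ divides $F$, we can replace $S$ by a canonical separator that divides $F$ in the same way. We can pass from one such separator to another one component at a time, using only $O(\varepsilon k)$ extra vertices per bag. The main step is to list few candidates for $F$ in a graph of unbounded treewidth. We do this by repeatedly doubling a flow.

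**Our contribution: lower bounds.** One would like an exact FPT algorithm, or at least an exponent of $n$ that does not depend on $\varepsilon$. Neither is possible when $\mathcal H$ is known only through the oracle.

**Theorem 3.** *Fix an integer $c\ge2$, and let $k=3c^2+2c-1$ and $\varepsilon=1/(3c+2)$. Suppose a deterministic algorithm produces the output specified in Theorem 1 for every hereditary and union-closed $\mathcal H$, accessing $\mathcal H$ only through oracle calls on induced subgraphs of $G$, with arbitrary parameters. Then, for infinitely many $n$, it makes $\Omega_c(n^{(c-1)/2})$ calls on some $n$-vertex instance.*

Thus no such algorithm runs in time $f(k,\varepsilon)\,n^{o(1/\varepsilon)}$, and the exponent of $n$ in Theorem 1 is optimal up to a constant factor.

Jansen, de Kroon, and Włodarczyk [14] also made the following conjecture for hereditary and union-closed classes. If $\mathcal H$-deletion can be solved in time $f(s)n^{O(1)}$ for solution size $s$ and in time $h(w)n^{O(1)}$ for treewidth $w$, then it can be solved in time $(f(O(k))+h(O(k)))n^{O(1)}$ for $\mathcal H$-treewidth $k$. This is false unless $\mathrm P=\mathrm{NP}$.

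**Theorem 4.** *There is a hereditary and union-closed class $\mathcal H$ for which $\mathcal H$-deletion can be solved in time $10^sn^{O(1)}$, and in time $h(w)n^{O(1)}$ for a computable $h$, but is NP-hard on graphs with $\mathrm{tw}_{\mathcal H}\le7$.*

**Organization.** Section 2 fixes notation. Section 3 proves Theorem 1, and Section 4 applies it to concrete classes. Section 5 proves Theorems 3 and 4. Section 6 lists open problems.

## 2 Preliminaries

**Graphs and graph classes.** Graphs are finite and simple. We write $V=V(G)$, and $N(X)$ and $N[X]$ for open and closed neighborhoods. Two vertex sets *touch* if they intersect or an edge joins them.

The class $\mathcal H$ is non-empty and closed under induced subgraphs and disjoint unions. We abbreviate $G[X]\in\mathcal H$ to $X\in\mathcal H$. A set $X$ is a *deletion set* if $G-X\in\mathcal H$. Given a graph and a parameter $s$, the oracle returns a minimum deletion set or reports that none has size at most $s$.

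**Separators.** An *$(X,Y)$-separator* is a set meeting every path from $X$ to $Y$; it may intersect $X\cup Y$. Minimality of separators refers to inclusion. We write $R(X,S)$ for the set of vertices reachable from $X\setminus S$ in $G-S$. A *separation* is a pair $(A,B)$ with $A\cup B=V$ and no edge between $A\setminus B$ and $B\setminus A$.

For disjoint $X,U\subseteq V$, an *$(X,U)$-region* is a set $Q$ with $X\subseteq Q\subseteq V\setminus U$ such that every component of $G[Q]$ meets $X$. It is *important* if every $(X,U)$-region $Q'\supsetneq Q$ has $|N(Q')|>|N(Q)|$. The neighborhoods of important regions are the usual important separators between $X$ and a new vertex adjacent to $U$.

**Theorem 5** ([9, 18], see [10, Chapter 8]). *There are at most $4^q$ important $(X,U)$-regions with at most $q$ neighbors. They can be listed in time $4^qn^{O(1)}$.*

**Theorem 6** ([9]). *Given disjoint terminal sets and an integer $q$, in time $4^qn^{O(1)}$ one can find a smallest set of non-terminals that separates every two of the terminal sets, or conclude that none has size at most $q$.*

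**$\mathcal H$-treewidth.** It is convenient to allow base components outside $\mathcal H$.

**Definition 7.** A *partial decomposition* of $G$ is a triple $(T,\chi,L)$, where $(T,\chi)$ is a tree decomposition and each vertex of $L\subseteq V$ occurs in exactly one bag. The *core* of a node $t$ is $\kappa(t)=\chi(t)\setminus L$. The *order* of the decomposition is the largest size of a core. The vertex sets of the components of $G[L]$ are its *petals*.

Each petal *sits at* a unique node, whose core contains its neighborhood. A *tree $\mathcal H$-decomposition* is a partial decomposition whose petals belong to $\mathcal H$ and sit at leaves. The condition on leaves can always be met by adding nodes. Its width is its order minus one, or zero if that is negative, and $\mathrm{tw}_{\mathcal H}(G)$ is the least possible width.

For rooted $T$, we write $\chi(T_t)$ for the union of the bags in the subtree of $t$. Our algorithms keep the number of nodes at most $n$ by absorbing any bag that is contained in a neighboring bag. This changes no petal and creates no new core.

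## 3 Approximating $\mathcal H$-treewidth

Throughout this section, let
$$p=k+1,\qquad K=\lfloor(1+\varepsilon)p\rfloor,\qquad \Gamma=(2/\varepsilon)^p\,n^{1/\varepsilon}.$$
We aim for order $K$ in time $\Gamma^{O(1)}$, and rescale $\varepsilon$ at the end.

Given a set $W$ of $K+1$ vertices, call a petal *harmful* if it meets $W$ and does not belong to $\mathcal H$. A petal contained in a harmless petal is harmless. A *$W$-solution* is a partial decomposition of order at most $K$ without harmful petals. We first show that it suffices to find $W$-solutions, and then show how to find them.

### 3.1 Restricting, gluing, and improving decompositions

Lemmas 8 and 10 adapt the pulling and improvement lemmas of Korhonen and Lokshtanov [17] to petals. Lemma 9 is the uncrossing step familiar from the duality between treewidth and brambles [3, 21].

Let $(T,\chi,L)$ be a partial decomposition rooted at $r$, let $(A,B)$ be a separation, and put $S=A\cap B$. The *restriction to $(A,B)$ at $r$* is $(T,\chi',L\setminus B)$, where
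$$\chi'(t)=(\chi(t)\cap A)\cup(S\cap\chi(T_t)).$$
This is a partial decomposition of $G[A]$ whose root core contains $S$. Each of its petals lies in an old petal at the same node. Its cores are
$$\kappa'(t)=(\kappa(t)\cap A)\cup S_t,\qquad\text{where } S_t=(S\cap\chi(T_t))\setminus\kappa(t).\tag{1}$$
Note also that every path from $\chi(T_t)$ to $\kappa(r)$ meets $\kappa(t)$.

**Lemma 8.** *If $G[B]$ contains $|S|$ disjoint paths from $S$ to $\kappa(r)$, then the restriction does not increase the order.*

*Proof.* Each of the paths that starts in $S_t$ meets $\kappa(t)$ at a later vertex. That vertex is not in $S$, so it lies in $B\setminus A$. Hence $|S_t|\le|\kappa(t)\setminus A|$, and (1) gives the claim. ∎

**Lemma 9.** *For $i=1,2$, let $\mathcal D_i$ be a partial decomposition of $G$ of order at most $K$, and let $P_i$ be a union of petals at a node $r_i$. Suppose $P_1$ and $P_2$ do not touch. In polynomial time one can compute a partial decomposition of $G$ of order at most $K$ on the two trees joined by the edge $r_1r_2$. Each of its petals at a node of $\mathcal D_i$ avoids $P_i$ and lies in a petal of $\mathcal D_i$ at that node.*

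*Proof.* Take a minimum $(N(P_1),N(P_2))$-separator $S$ in $G-P_1-P_2$. There is a separation $(A_1,A_2)$ of $G$ with $A_1\cap A_2=S$, $N[P_2]\subseteq A_1$, and $N[P_1]\subseteq A_2$. By Menger's theorem, $G[A_2]$ contains $|S|$ disjoint paths from $S$ to $N(P_1)$, and symmetrically for $G[A_1]$. Restrict $\mathcal D_1$ to $(A_1,A_2)$ at $r_1$, restrict $\mathcal D_2$ to $(A_2,A_1)$ at $r_2$, and join the roots. Lemma 8 bounds the order, and $A_i\cap P_i=\emptyset$. ∎

**Lemma 10.** *Let $\mathcal D$ be a partial decomposition of order $K+1$ whose petals belong to $\mathcal H$, and let $W$ be a core of size $K+1$. Given a $W$-solution, one can compute in polynomial time a partial decomposition of order at most $K+1$ whose petals belong to $\mathcal H$ and which has fewer nodes with a core of size $K+1$.*

*Proof.* Root $\mathcal D=(T,\chi,L)$ at a node $r$ with core $W$. Let $d(v)$ be the depth of the highest node containing $v$, plus one if $v\in L$. Give $v$ weight $\omega(v)=n^2+1+d(v)$. Then a separator of minimum weight also has minimum size.

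Let $\mathcal E$ be the $W$-solution, and let $X$ be the union of its cores. Suppose $\mathcal E$ has a petal $P$ disjoint from $W$ for which $N(P)$ is not a minimum-weight $(W,N(P))$-separator. Take a minimum-weight one, $S$, and put $B=V\setminus R(W,S)$ and $A=R(W,S)\cup S$. Then $W\subseteq A$ and $N[P]\subseteq B$. By Menger's theorem, $G[B]$ contains $|S|$ disjoint paths from $S$ to $N(P)$.

Restrict $\mathcal E$ to $(A,B)$ at the node of $P$, and attach to that node a new node with bag $B$ and core $S$. By Lemma 8 the result is a $W$-solution, since the petals at the new node avoid $W$. The union of the cores becomes $(X\setminus B)\cup S$. This has smaller weight than $X$, because $N(P)\subseteq X\cap B$. After polynomially many such steps, no such petal $P$ remains.

Now, for each petal $P$ of $\mathcal E$ disjoint from $W$, remove $P$ from its bag and attach there the restriction of $\mathcal D$ to $(N[P],V\setminus P)$ at $r$. The result is a partial decomposition of $G$ whose petals belong to $\mathcal H$.

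To bound its cores, fix $P$ and $t\in V(T)$. Put $S=N(P)$ and $O=\kappa(t)\setminus N[P]$, and let $S_t$ be as in (1). Consider a path from $W$ that stops at its first vertex in $S$. It avoids $P$, and if it ends in $S_t$, then it meets $O$. So $(S\setminus S_t)\cup O$ is a $(W,S)$-separator, and therefore $\omega(S_t)\le\omega(O)$.

Every vertex of $S_t$ is strictly heavier than every vertex of $O$. Hence $|S_t|<|O|$, or both sets are empty. By (1), the copy of $t$ made for $P$ has a core of size at most $K+1$, with equality only if $|\kappa(t)|=K+1$ and $\kappa(t)\subseteq N[P]$. Since $|N(P)|\le K$, this forces $\kappa(t)$ to meet $P$. It therefore happens for at most one $P$, and for no $P$ when $t=r$. ∎

### 3.2 Finding base components

The next lemma solves exactly the weak coverage problem that is 2-approximated in [14]. We take from that paper the idea of maintaining and improving a global deletion set. We combine it with the use of important separators for the parts cut off by a solution, as in [19].

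**Lemma 11.** *Given $G$, $Z\subseteq V$, and $q\ge0$, one can find a set $Y$ with $|Y|\le q$ and $R(Z,Y)\in\mathcal H$, or conclude that none exists. This takes time $2^{O(q)}n^{O(1)}$ and uses oracle calls on induced subgraphs with parameter at most $q$.*

*Proof.* Maintain a deletion set $X$ of $G$, initially $V$. We search over pairs $(Y_0,X_0)$, starting from $(\emptyset,\emptyset)$. At a pair, put $G'=G-Y_0$ and $C_0=R(Z,Y_0)$, and perform the first applicable step.

1. If $|X_0|=q+1$, call the oracle on $G-(X\setminus X_0)$ with parameter $q$. If it returns a set $X_1$, replace $X$ by the smaller deletion set $(X\setminus X_0)\cup X_1$ and restart the search.
2. If $X\cap C_0\subseteq X_0$, call the oracle on $G[C_0]$ with parameter $q-|Y_0|$. If it returns a set $Y_1$, output $Y_0\cup Y_1$.
3. Otherwise pick $x\in(X\cap C_0)\setminus X_0$. In one branch, add $x$ to $X_0$. If $x\notin Z$, also branch over the important $(\{x\},Z\setminus Y_0)$-regions $D$ of $G'$ with $1\le|N_{G'}(D)|\le q-|Y_0|$, adding $N_{G'}(D)$ to $Y_0$.

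Every output is valid, and there are at most $n$ restarts. The measure $2q+1-|Y_0|-|X_0|$ drops by one in the first branch, and by $j$ in at most $4^j$ other branches. As $\frac1{10}+\sum_{j\ge1}(\frac4{10})^j<1$, each search has at most $10^{2q+1}$ leaves.

Suppose a solution exists. Choose a solution $Y$ that minimizes $|Y|$ and then the size of $C=R(Z,Y)$. Then $Y=N(C)\cup(Z\setminus C)$. Call the components of $G-Y$ outside $C$ *shadows*. Call a pair *correct* if $Y_0\subseteq Y$ and $X_0\subseteq C\cup Y$. We show that a correct pair leads to a restart, an output, or another correct pair.

In Step 1, the shadows avoid $X_0$. So $Y\setminus(X\setminus X_0)$ is a deletion set of $G-(X\setminus X_0)$, and the call succeeds. In Step 2, the parts of shadows inside $C_0$ avoid $X$. So $Y\cap C_0$ is a deletion set of $G[C_0]$, and the call succeeds.

In Step 3, the first branch is correct unless $x$ lies in a shadow $D$. In that case $\emptyset\ne N_{G'}(D)\subseteq Y$, and it remains to show that $D$ is important. Suppose a region $D'\supsetneq D$ has no more neighbors in $G'$. Put $Y'=(Y\setminus N_{G'}(D))\cup N_{G'}(D')$. Then $|Y'|\le|Y|$, $N_G(D')\subseteq Y'$, and $Y\subseteq Y'\cup D'$. So $R(Z,Y')$ avoids $D'$ and $Y$, and hence lies in $C$. By the choice of $Y$ it equals $C$, which gives $Y\subseteq Y'$. But the connected set $D'$ contains a vertex of $N_{G'}(D)$, and that vertex lies in $Y\setminus Y'$. This is a contradiction. ∎

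### 3.3 Splitting an unknown separator

Let $D\subseteq V$, and suppose the vertices of $N(D)$ have colors from $\{0,1,2\}$. A *crossing* of $D$ is a path that starts in $N(D)$ at color 1, ends in $N(D)$ at color 2, and has a non-empty interior contained in $D$. Let $\lambda(D)$ be the maximum number of crossings with disjoint interiors.

The following lemma doubles this number, except on a chain of small separators. It is a relative of the duality between almost disjoint paths and separator chains of Fomin et al. [12].

**Lemma 12.** *Let $\lambda=\lambda(D)\ge1$. In polynomial time one can compute a path decomposition $(V_1,\dots,V_m)$ of $G[D]$ with $m\le4|D|$ and $|V_i\cap V_{i+1}|\le2\lambda$, together with $2\lambda$ crossings, not necessarily distinct. Each vertex of $D$ lies on at most two of the crossings, and each vertex of $D$ that lies on two belongs to at least two bags.*

*Proof.* Use the standard flow network. It has a *vertex arc* $v^-v^+$ for each $v\in D$, and arcs $u^+v^-$ and $v^+u^-$ for each edge $uv$ of $G[D]$. The source has an arc to $v^-$ if $v$ has a neighbor of color 1 in $N(D)$. Likewise $v^+$ has an arc to the sink if $v$ has such a neighbor of color 2.

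Doubling $\lambda$ disjoint crossings gives an integral flow of value $2\lambda$ with at most two units on each vertex arc. Define an auxiliary digraph consisting of

- all non-vertex arcs,
- the vertex arcs that carry no flow, and
- the reverses of all arcs that carry flow.

If the reverse of a vertex arc carrying two units lies on a directed cycle, push one unit around that cycle. This reduces the number of vertex arcs carrying two units. Repeat until no such cycle exists, and extract $2\lambda$ crossings from the final flow.

Number the strong components of the final auxiliary digraph $1,\dots,m$, so that no arc goes from a smaller to a larger number. Then $m\le2|D|+2\le4|D|$. Let $a(v)$ and $b(v)$ be the numbers of $v^-$ and $v^+$. Put $v$ into $V_i$ for all $i$ with $a(v)\le i\le\max(a(v),b(v))$. For an edge $uv$ we have $a(u)\le b(v)$ and $a(v)\le b(u)$, so this is a path decomposition. A vertex carrying two units has $a(v)<b(v)$ and so lies in two bags.

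Finally, consider the network nodes numbered at most $i$. No flow enters this set, since no auxiliary arc leaves it. For $v\in V_i\cap V_{i+1}$, the arc $v^-v^+$ leaves the set. It is therefore not auxiliary, so it carries flow. Hence $|V_i\cap V_{i+1}|\le2\lambda$. ∎

A *cut* is a pair $(Z,S)$, where $Z\subseteq W$ and $S$ is a $(Z,W\setminus Z)$-separator. It is *minimal* if $S$ is a minimal such separator.

**Lemma 13.** *In time $\Gamma^{O(1)}$ one can compute a family $\mathcal F_0$ of supersets of $W$, each of size $O(p\log(2/\varepsilon))$, with the following property. For every minimal cut $(Z,S)$ with $|S|\le p$, there is $F\in\mathcal F_0$ such that each component of $G-F$ contains at most $\delta:=\varepsilon p/3$ vertices of $S$.*

*Proof.* Fix $(Z,S)$. Give color 0 to $S$, color 1 to $R(Z,S)$, and color 2 to all other vertices. No edge joins colors 1 and 2. We describe a procedure that builds $F$ by guessing, and then count its runs. It starts with $F=W$ and guesses the color of each vertex that enters $F$.

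We use one fact about a set $D\subseteq V\setminus W$:

> ($*$) Let a path run from a vertex of color 1 to a vertex of color 2, both outside $D$, and meet $S$ only inside $D$. Then it contains a crossing of $D$.

Indeed, among its vertices outside $D$, some vertex of color 1 is followed by one of color 2.

By minimality, each $v\in S$ lies on a path from $Z$ to $W\setminus Z$ that meets $S$ only in $v$. So ($*$) gives $\lambda(D)\ge1$ whenever $D$ meets $S$. Also $\lambda(D)\le|S\cap D|$, since every crossing meets $S$.

*Halving a component.* Let $D^0$ be a component of $G-F$ that contains $s\ge1$ vertices of $S$. We work in rounds. In round $j$ we have a set $D^j$ with $N(D^j)\subseteq F$. Write $s_j=|S\cap D^j|$ and $\lambda_j=\lambda(D^j)$.

Apply Lemma 12 to $D^j$. Let $D_i$ be the set of vertices that occur only in $V_i$, and let $M_i=V_i\setminus D_i$, so that $|M_i|\le4\lambda_j$. Guess the least $i$ such that $V_1\cup\dots\cup V_i$ contains at least half of $S\cap D^j$. Add $M_i$ to $F$ and put $D^{j+1}=D_i$. Each component of $G[D^j]-M_i$ outside $D^{j+1}$ contains at most $s/2$ vertices of $S$. Stop once $s_{j+1}\le s/2$.

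Of the $2\lambda_j$ crossings from Lemma 12, at most $2(s_j-s_{j+1})$ meet $S$ outside $D^{j+1}$. By ($*$), the others contain crossings of $D^{j+1}$, and these have disjoint interiors. Thus $\lambda_{j+1}\ge2\lambda_j-2(s_j-s_{j+1})$, or equivalently
$$2s_{j+1}-\lambda_{j+1}\le(2s_j-\lambda_j)-\lambda_j.$$
The potential $2s_j-\lambda_j$ is non-negative and starts at most at $2s$. Hence $\sum_j\lambda_j\le2s$, summed over the rounds performed. So the halving terminates and adds at most $8s$ vertices to $F$. Afterwards, every component of $G-F$ inside $D^0$ contains at most $s/2$ vertices of $S$.

To enumerate the runs, we keep a budget $b$, initially $2s$. A round on a set $D$ is allowed only if $1\le\lambda\le b$ for $\lambda=\lambda(D)$, and it costs $\lambda$. We try every index, every coloring of $M_i$, and both stopping and continuing. The number $t(D,b)$ of runs satisfies
$$t(D,b)\le3^{4\lambda}\Big(4|D|+\sum_it(D_i,b-\lambda)\Big).$$
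The sets $D_i$ are disjoint, so induction gives $t(D,b)\le4|D|\cdot162^b$.

*The whole procedure.* While some component of $G-F$ contains $s>\delta$ vertices of $S$, guess the component and $s$, and halve it. Consider the halved components that contain a given $v\in S$. Their values $s$ lie in $(\delta,p]$ and drop by a factor of at least two each time. So there are at most $\log_2(2p/\delta)=\log_2(6/\varepsilon)$ of them, and their reciprocals sum to at most $2/\delta$.

Summing over $v\in S$ shows that the values $s$ of all halvings total at most $p\log_2(6/\varepsilon)$, and that there are at most $2p/\delta=6/\varepsilon$ halvings. Let $\mathcal F_0$ consist of the outcomes of all runs that respect these two bounds. Their number is
$$3^{|W|}\cdot n^{O(1/\varepsilon)}\cdot162^{2p\log_2(6/\varepsilon)}=\Gamma^{O(1)},$$
and each has size at most $|W|+8p\log_2(6/\varepsilon)$. ∎

### 3.4 Candidate separators

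Let $\mathcal F$ consist of the unions of one to six members of $\mathcal F_0$. A *pattern* on $F\in\mathcal F$ is a map $\pi\colon F\to\{0,1,\dots,8\}$. A set $S$ *realizes* $\pi$ if $S\cap F=\pi^{-1}(0)$ and no component of $G-S$ contains two vertices of $F$ with different values.

A path that violates the second condition has a violating subpath with no interior vertex in $F$. This gives the following.

**Observation 14.** *Let $S$ and $S'$ realize $\pi$, and let $D$ be a component of $G-F$. Then $(S\setminus D)\cup(S'\cap D)$ realizes $\pi$. In particular, if $S$ is a smallest realization, then $|S\cap D|\le|S'\cap D|$.*

We build a family $\mathcal S_0$. For each $F\in\mathcal F$ and each pattern $\pi$ on $F$, put $G'=G-\pi^{-1}(0)$ and include the following sets.

- **(a)** One smallest realization of $\pi$, if it has size at most $p$.
- **(b)** All sets $F'\cup N_{G'}(Q)$, where $F'\subseteq F$ and $Q$ is an important $(\pi^{-1}(1),N_{G'}[\pi^{-1}(2)])$-region of $G'$ with at most $p$ neighbors. We skip this item if the two defining sets intersect.

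Next, for each $F\in\mathcal F$ and $S,S'\in\mathcal S_0$, order the components $D$ of $G-F$ so that those with $|S'\cap D|\le|S\cap D|$ come first. Starting from $S$, replace $S\cap D$ by $S'\cap D$ for one component after another. Call the resulting sequence the *slide* from $S$ to $S'$ along $F$. Let $\mathcal S\supseteq\mathcal S_0$ consist of all sets that occur in slides.

By Lemma 13 and Theorems 5 and 6, the family $\mathcal S$ can be computed in time $\Gamma^{O(1)}$. The sets in (b) serve to round minimal cuts.

**Lemma 15.** *Let $(Z,S)$ be a minimal cut with $|S|\le p$, and let $F\in\mathcal F$. Let $\pi$ be the pattern on $F$ that is 0 on $S$, 1 on $R(W\setminus Z,S)$, and 2 elsewhere. Then $\pi$ has a realization $\widehat S$ such that*

1. *$|\widehat S\cap D|\le|S\cap D|$ for every component $D$ of $G-F$,*
2. *$R(Z,\widehat S)\cap S=\emptyset$, and*
3. *$\widehat S\cup F'\in\mathcal S_0$ for every $F'\subseteq F$.*

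*Proof.* Consider regions as in (b). Each region $Q$ satisfies $Q\cap F=\pi^{-1}(1)$ and $N_{G'}(Q)\cap F=\emptyset$. Moreover, for a component $D$ of $G-F$, the set $N_{G'}(Q)\cap D$ depends only on $Q\cap D$.

The set $Q_0=R(W\setminus Z,S)$ is a region, and minimality gives $N_{G'}(Q_0)=S\setminus F$. Choose a maximal region $Q\supseteq Q_0$ subject to $|N_{G'}(Q)\cap D|\le|S\cap D|$ for all $D$.

We claim that $Q$ is important. Otherwise some region $Q'\supsetneq Q$ has no more neighbors. Then some $D$ satisfies $Q'\cap D\ne Q\cap D$ and $|N_{G'}(Q')\cap D|\le|N_{G'}(Q)\cap D|$. The region $Q\cup(Q'\cap D)$ contradicts maximality.

So $\widehat S=\pi^{-1}(0)\cup N_{G'}(Q)$ realizes $\pi$ and satisfies (1) and (3). The vertices of $Z\setminus\widehat S$ have value 2, so $R(Z,\widehat S)$ avoids $Q\cup\widehat S$. This set contains $S$, which proves (2). ∎

### 3.5 The decomposition algorithm

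The algorithm derives cuts $(Z,S)$ with $S\in\mathcal S$ by two rules, until neither yields a new cut.

- **Base.** Derive $(Z,S)$ if some $Y$ satisfies $|S\cup Y|\le p$ and $R(Z,S\cup Y)\in\mathcal H$.
- **Join.** From $(Z_1,S_1)$ and $(Z_2,S_2)$, derive a cut $(Z_1\cup Z_2,S)$ if $|S_1\cup S_2\cup S|\le K$.

We test Base by applying Lemma 11 to $G-S$. The two premises of Join may coincide, so a derived cut $(Z,S)$ yields every cut $(Z,S')$ with $S'\in\mathcal S$ and $|S\cup S'|\le K$. The whole computation takes time $\Gamma^{O(1)}$.

The separators in a derivation need not be nested. Lemma 9 makes up for this.

**Lemma 16.** *Within the same time bound, one can compute for each derived cut $(Z,S)$ a partial decomposition of $G$ of order at most $K$ whose harmful petals all sit at one node and lie in $R(W\setminus Z,S)$. In particular, a derived cut with $Z=W$ yields a $W$-solution.*

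*Proof.* For Base, take a single node with bag $V$ and core $S\cup Y$. A harmful petal avoids $Z$, so it meets $W\setminus Z$ and lies in $R(W\setminus Z,S)$.

For Join, let $\mathcal D_1$ and $\mathcal D_2$ be the decompositions of the premises. Start with a single node $r$ with bag $V$ and core $S_1\cup S_2\cup S$. The petals at $r$ that meet $Z_1$ lie in $R(Z_1,S_1)$. Hence they do not touch the harmful petals of $\mathcal D_1$. Apply Lemma 9 to these two unions of petals. Afterwards all harmful petals sit at $r$ and avoid $Z_1$.

The petals at $r$ still avoid $S_2$, so we can repeat this step with $Z_2$ and $\mathcal D_2$. The remaining harmful petals sit at $r$, avoid $S$, and meet $W\setminus(Z_1\cup Z_2)$, as required. ∎

**Lemma 17.** *If $\mathrm{tw}_{\mathcal H}(G)\le k$, then a cut with $Z=W$ is derived.*

*Proof.* Take a rooted tree $\mathcal H$-decomposition $(T,\chi,L)$ of order at most $p$. By adding nodes whose bags are copies of cores, we may assume that every inner node has two children, that petals sit at leaves, and that each $w\in W$ lies in some leaf bag. Assign each $w$ to one such leaf. Let $Z_t$ be the set of vertices assigned to leaves in the subtree of $t$.

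For a non-root node $t$ with parent $t'$, the set $\kappa(t)\cap\kappa(t')$ separates $Z_t$ from $W\setminus Z_t$. Choose a subset $S_t$ of it such that $(Z_t,S_t)$ is a minimal cut. At the root, $Z_t=W$ and we put $S_t=\emptyset$. Write $Q_t=R(W\setminus Z_t,S_t)$.

Let $B_t\subseteq\kappa(t)$ be the union of the sets $S_u$, where $u$ is $t$ or a child of $t$. Let $F_t$ be the union of the sets that Lemma 13 provides for these at most three cuts. Then
$$|B_t|\le p\quad\text{and}\quad|B_t\cap D|\le\varepsilon p\ \text{ for every component $D$ of $G-F_t$.}\tag{2}$$
Obtain $\widehat S_t$ by applying Lemma 15 to $(Z_t,S_t)$ with $F=F_t\cup F_{t'}$, or with $F=F_t$ at the root. Then $(Z_t,\widehat S_t)$ is a cut and $|\widehat S_t|\le|S_t|$. We prove from the leaves upwards that this cut is derived.

*Leaves.* Put $Y=\kappa(t)\setminus S_t$, so that $|\widehat S_t\cup Y|\le p$. By Lemma 15(2), the set $R(Z_t,\widehat S_t\cup Y)$ avoids $\kappa(t)$. It therefore lies in $\chi(t)\cap L\in\mathcal H$, and Base applies.

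*Inner nodes.* Let $t$ have children $t_1$ and $t_2$, and let $u$ range over $\{t,t_1,t_2\}$. Define a pattern on $F_t$ that is 0 on $B_t$ and otherwise records which of the three sets $Q_u$ contain the vertex. The set $B_t$ realizes it, so $\mathcal S_0$ contains a smallest realization $\widehat B$.

For each $u$, let $\pi_u$ be the coarser pattern on $F_t$ that is 0 on $B_t$, 1 on $Q_u\setminus B_t$, and 2 elsewhere. Every realization of $\pi_u$ forms a cut with $Z_u$. The set $\widehat B$ realizes $\pi_u$. By Lemma 15, so does
$$S'_u=\widehat S_u\cup(B_t\cap F_t)\in\mathcal S_0.$$

Both $\widehat B$ and $S'_u$ agree with $B_t$ on $F_t$. Both have at most $|B_t\cap D|$ vertices in each component $D$ of $G-F_t$. For $\widehat B$ this is Observation 14. For $S'_u$ it follows from Lemma 15(1), since that lemma was applied to a superset of $F_t$. By (2), both sets have size at most $p$.

Consider the slide from $S'_u$ to $\widehat B$ along $F_t$. All its sets realize $\pi_u$, by Observation 14. Their sizes first weakly decrease and then increase, so they are at most $p$. By (2), the union of two consecutive sets has size at most $p+\varepsilon p$, hence at most $K$. Also $\widehat S_u\subseteq S'_u$. Repeated use of Join now shows that $(Z_u,\widehat S_u)$ is derived if and only if $(Z_u,\widehat B)$ is derived.

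By induction, $(Z_{t_1},\widehat B)$ and $(Z_{t_2},\widehat B)$ are derived. Join gives $(Z_t,\widehat B)$, and hence $(Z_t,\widehat S_t)$. At the root, $Z_t=W$. ∎

*Proof of Theorem 1.* We add the vertices of $G$ one at a time. For the current induced subgraph, we maintain a partial decomposition of order at most $K$ whose petals belong to $\mathcal H$. A new vertex is put into every core, which gives order at most $K+1$.

While some core $W$ has size $K+1$, run the derivation for $W$ in the current subgraph. If no cut with $Z=W$ is derived, then by Lemma 17 this subgraph, and hence $G$, has $\mathcal H$-treewidth larger than $k$. Otherwise Lemmas 16 and 10 reduce the number of cores of size $K+1$. There are at most $n^2$ such steps in total, each taking time $\Gamma^{O(1)}$. Only Lemma 11 uses the oracle, with parameter at most $p=k+1$.

Finally, run this algorithm with $\varepsilon/2$ in place of $\varepsilon$. The width is at most $\lfloor(1+\varepsilon/2)(k+1)\rfloor-1$. This is 0 for $k=0$ and at most $(1+\varepsilon)k$ for $k\ge1$. ∎

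## 4 Applications

Besides Corollary 2, Theorem 1 improves the ratio from 5 to $1+\varepsilon$ for the concrete classes treated in [14].

**Corollary 18.** *For every fixed $\varepsilon>0$, $\mathcal H$-treewidth can be $(1+\varepsilon)$-approximated*

- *in time $2^{O(k)}n^{O(1)}$ if $\mathcal H$ is the class of bipartite graphs, the class of interval graphs, or a class defined by finitely many connected forbidden induced subgraphs;*
- *in time $2^{O(k\log k)}n^{O(1)}$ if $\mathcal H$ is the class of planar graphs or of chordal graphs.*

*Proof.* For solution size $s$, $\mathcal H$-deletion can be solved in time $2^{O(s)}n^{O(1)}$ for the first group [20, 7, 6] and in time $2^{O(s\log s)}n^{O(1)}$ for the second [15, 8]. Use these algorithms as the oracle. ∎

## 5 Lower bounds

### 5.1 The exponent of $n$

We hide an optimal decomposition behind two secrets: a separator and a small deletion set. A query reveals nothing unless it nearly guesses one of them.

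*Proof of Theorem 3.* Let $m\ge3c^2+3c$ be large. The graph $G_0$ consists of disjoint cliques $A$ and $B$ of size $m$, and cliques $V_{j,i}$ of size $3c$ for $j\in[c]$ and $i\in[m]$. We call the latter *layers*. For each $j$, consecutive members of the *chain* $A,V_{j,1},\dots,V_{j,m},B$ are completely joined.

Choose $\sigma$ such that at least $m^{c-1}/c$ vectors in $[m]^c$ have coordinate sum $\sigma$. For $X\subseteq V(G_0)$, let $\ell_j(X)$ and $r_j(X)$ be the first and last index $i$ with $X\cap V_{j,i}=\emptyset$. If there is no such index, they are $m+1$ and $0$, respectively. Call $X$ *bad* if at least one of the following holds.

- **(B1)** $X$ meets $A$, $B$, and all layers of some chain.
- **(B2)** $|A\setminus X|<3c$ and $\sum_j\ell_j(X)\ge\sigma$.
- **(B3)** $|B\setminus X|<2c$, or both $|B\setminus X|<3c$ and $\sum_jr_j(X)<\sigma$.

This defines the *plain instance*. A *secret* is a pair $(x,Y)$, where $x\in[m]^c$ has sum $\sigma$ and $Y\subseteq A$ has size $2c$. In the *instance of $(x,Y)$*, condition (B2) is waived for the sets $X$ with $\ell(X)=x$ and $X\cap Y=\emptyset$. In every instance, supersets of bad sets are bad, and every bad set has a bad connected component.

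*From bad sets to graph classes.* Let $n_0=|V(G_0)|$. Obtain $G$ by attaching to the $i$-th vertex of $G_0$ a private cycle of length $n_0+i$ through that vertex. Then $G$ has $n=O_c(m^2)$ vertices. For $X\subseteq V(G_0)$, let $\widehat X$ be the union of the private cycles of its vertices.

For each instance, let $\mathcal H$ forbid as induced subgraphs the graphs $G[\widehat X]$ with $X$ connected and bad. This class is hereditary and union-closed. For $U\subseteq V(G)$, let $U^\circ$ be the set of vertices of $G_0$ whose private cycle lies in $U$. Each private cycle is the only cycle of its length in $G$. Hence $G[U]\in\mathcal H$ if and only if $U^\circ$ is not bad. The deletion number of $G[U]$ is therefore the least number of vertices whose removal makes $U^\circ$ not bad.

*The instance of a secret has $\mathrm{tw}_{\mathcal H}(G)\le k$.* Let $S=\bigcup_jV_{j,x_j}$, and let $Y'\subseteq B$ have size $2c$. Use two nodes with cores $S\cup Y$ and $S\cup Y'$, one for each side of $S$. The side containing $A\setminus Y$ is not bad because of the waiver, and the side containing $B\setminus Y'$ is not bad either. So all petals belong to $\mathcal H$, and the order is $3c^2+2c=k+1$.

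*The plain instance has $\mathrm{tw}_{\mathcal H}(G)\ge k+c$.* For each $S\subseteq V(G_0)$ with $|S|<3c^2+3c$, we select a bad component of $G_0-S$. If some chain has no layer inside $S$, select the component that meets both $A$ and $B$. Otherwise $S$ consists of exactly one layer $V_{j,y_j}$ per chain and fewer than $3c$ further vertices. Then select the component meeting $A$ if $\sum_jy_j\ge\sigma$, and the component meeting $B$ if not.

Any two selected sets touch. This is clear if both meet $A$ or both meet $B$. Otherwise they come from vectors with $\sum_jy_j\ge\sigma>\sum_jy'_j$, so $y_j>y'_j$ for some $j$. Then the first set meets $V_{j,y_j-1}$ and the second meets $V_{j,y_j}$.

The corresponding sets $\widehat X$ thus form a bramble [21]. By the Helly property of subtrees, every tree $\mathcal H$-decomposition of $G$ has a bag that meets all of them. No $\widehat X$ fits in a petal, so the core of that bag meets all of them too. Projecting this core to $G_0$ gives a set that meets every selected component. Hence the core has size at least $3c^2+3c=k+c+1$.

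Since $\varepsilon k<c$, the algorithm must report $\mathrm{tw}_{\mathcal H}(G)>k$ on the plain instance. It must not do so on the instance of a secret.

*Queries reveal little.* Say that $X\subseteq V(G_0)$ *exposes* $(x,Y)$ if

1. $|A\setminus X|<3c$ and $|Y\setminus X|>c$, or
2. $|X\cap V_{j,x_j}|<|X\cap V_{j,i}|$ for all $j$ and all $i<x_j$.

Fix $X$ and choose the secret uniformly at random. The first event has probability at most $\binom{3c}{c}(2c/m)^c$. The second holds for at most $(3c+1)^c$ vectors $x$. So $X$ exposes the secret with probability $O_c(m^{1-c})$.

Suppose $X$ does not expose $(x,Y)$. We claim that the largest non-bad subsets of $X$ have the same size in the plain instance and in the instance of $(x,Y)$. Let $X'$ be a largest one in the latter, and suppose that it is bad in the plain instance. Then $|A\setminus X'|<3c$, $\ell(X')=x$, and $X'\cap Y=\emptyset$. Since (1) fails, $|X\cap Y|\ge c$. Since (2) fails, there are $j$ and $i<x_j$ with $|X\cap V_{j,i}|\le|X\cap V_{j,x_j}|$.

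Modify $X'$ as follows. Remove $V_{j,i}$ and add $X\cap V_{j,x_j}$. Then add $X\cap Y$ and remove $c$ vertices of $B$, or all remaining ones if fewer are left. The size does not decrease. The new set misses a layer in every chain, has $\sum_j\ell_j<\sigma$, and misses at least $3c$ vertices of $B$. So it is not bad in the plain instance, which proves the claim.

Now run the algorithm on the plain instance. If it makes fewer than $\gamma_cm^{c-1}$ calls, for a suitable constant $\gamma_c>0$, then some secret is not exposed by $U^\circ$ for any queried graph $G[U]$. Every deletion set for the plain class is also one for the class of this secret. By the claim, all oracle answers are therefore valid for that class too. The algorithm then answers incorrectly on the instance of the secret. As $n=O_c(m^2)$, the theorem follows. ∎

### 5.2 Deletion parameterized by $\mathcal H$-treewidth

*Proof of Theorem 4.* To *inflate* a graph, replace its vertices by non-empty cliques, called *parts*, and its edges by complete joins. Let $\mathcal B$ be the class of inflations of graphs of maximum degree at most two.

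A graph outside $\mathcal B$ has a vertex with three neighbors such that these four vertices have distinct closed neighborhoods. Adding one distinguishing vertex per pair gives a connected induced subgraph outside $\mathcal B$ on at most 10 vertices. The *small obstructions* are the connected graphs outside $\mathcal B$ on at most 10 vertices, together with the inflation $J$ of the four-vertex path with part sizes $1,3,3,1$. An inflated cycle of length at least 8 contains an induced $J$ exactly when two consecutive parts have size at least 3.

For a non-empty bit string $y$, let $N=4|y|+4$. The *necklace* $C(y)$ is an inflated cycle of length $N$. Its part sizes are $N,2,4,2$, followed by a block $2,2,3,2$ for each bit 0 and a block $2,3,2,2$ for each bit 1. The necklace determines $y$.

Let $\mathcal H$ forbid as induced subgraphs the small obstructions, and all $C(y)$ in which $y$ is a self-delimiting code of a CNF formula followed by an assignment that does not satisfy it. All forbidden graphs are connected, so $\mathcal H$ is hereditary and union-closed.

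*Solution size.* Branch on small obstructions until none remains, which gives at most $10^s$ branches. A remaining component can contain a necklace only if it is an inflated cycle of the same length. The necklace must then embed part by part, under one of $2N$ rotations and reflections. No two consecutive parts have size at least 3, so each of these alignments admits at most one string $y$.

Membership in $\mathcal H$ can thus be tested in polynomial time for these graphs. Moreover, deleting a part of size at most 2 destroys all necklaces in a component. An optimal deletion set for each component can therefore be found by brute force in polynomial time.

*Treewidth.* A graph of treewidth $w$ has no clique on $w+2$ vertices, so only necklaces with $N\le w+1$ can occur in it. This leaves a finite, computable list of forbidden induced subgraphs. The optimization version of Courcelle's theorem [10, Chapter 7] gives the claimed algorithm.

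*Hardness.* Given a formula $\varphi$ with $t$ variables, build $G_\varphi$ like a necklace for $\varphi$ and an assignment, but use the block $2,3,3,2$ for each of the $t$ assignment bits. Each such block contains $J$, and still does after one deletion from an outer part. So a deletion set of size at most $t$ removes exactly one vertex from a middle part of each such block.

What remains is the necklace of $\varphi$ and an assignment, and every assignment can arise. This graph contains no small obstruction. It contains no other necklace, since necklaces of equal length have equally many vertices. Hence $G_\varphi$ has a deletion set of size at most $t$ if and only if $\varphi$ is satisfiable.

Finally, cliques belong to $\mathcal H$, so the part of size $N$ can be a petal. The other parts form an inflated path. Take as cores the unions of two consecutive parts of this path, each together with its first part. These have at most 8 vertices, and the last one contains the neighborhood of the petal. Thus $\mathrm{tw}_{\mathcal H}(G_\varphi)\le7$. ∎

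## 6 Conclusion

An oracle for $\mathcal H$-deletion gives every approximation ratio above 1 in single-exponential time. In the oracle model, the exponent of $n$ must grow linearly in $1/\varepsilon$. We do not know whether the factor $(2/\varepsilon)^{O(k)}$ can be reduced to $2^{O(k)}$ with an absolute constant in the exponent.

Theorem 3 does not restrict algorithms tailored to one class. For treewidth or bipartite-treewidth, a running time of $2^{O_\varepsilon(k)}n^{O(1)}$ with an absolute exponent of $n$ remains possible. The class in Theorem 4 is artificial, and the conjecture of [14] may still hold for CMSO-definable classes.
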